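\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=22mm]{geometry}
\usepackage{lmodern,amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\cro}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}
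\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\rho}{\varrho}

\title{The extremal process of branching Brownian motion\\ in a Banach space and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the extremes of branching Brownian motion in an arbitrary separable Banach space. For every Gaussian law and every norm, the largest norm of a particle is tight around the annealed free energy minus Bramson's term $\frac{3}{2\sqrt2}\log t$, although this centring can exceed $\sqrt2t$ by any power $t^\alpha$ with $0<\alpha<1/2$. Every limit point of the extremal process is a Cox process decorated by the one-dimensional cluster. The process converges as soon as the direction of a single Gaussian vector, conditioned to be large, converges. The main observation is that Talagrand's majorizing measure condition turns into Kolmogorov's integral test for a barrier that the particles obey. We also show that the constant in the probability of a large displacement is the same in every space. Applications include branching stationary Gaussian fields and branching Brownian motion under Ornstein-Uhlenbeck dynamics.
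\end{abstract}

\section{Introduction}

The extremes of branching Brownian motion serve as a template for the whole class of log-correlated fields. Three features recur throughout this class: a logarithmic correction to the position of the maximum, a random shift given by a derivative martingale, and clusters of particles around each high point. In this article we ask what becomes of them when the particles move in a space of infinite dimension.

We first recall the picture on the line. Particles split in two at rate one and follow independent Brownian motions, starting from one particle at $0$. Write $\cN_t$ for the population at time $t$, $Y_t(u)$ for the position of $u\in\cN_t$, and
\[
M^0_t=\max_{u\in\cN_t}Y_t(u),\qquad m^0_t=\sqrt2t-\tfrac{3}{2\sqrt2}\log t .
\]
Bramson \cite{Bra83} proved that $M^0_t-m^0_t$ converges in law. Lalley and Sellke \cite{LS87} described the limit through the a.s.\ positive limit $Z$ of the \emph{derivative martingale} $\sum_{u}(\sqrt2t-Y_t(u))\e^{\sqrt2Y_t(u)-2t}$. By \cite{ABBS13,ABK13}, the point measure $\sum_u\delta_{Y_t(u)-m^0_t}$ converges in law to
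\begin{equation}\label{eq:1d}
\sum_{i,j}\delta_{y_i+d_i^j}.
\end{equation}
Here, given $Z$, the $y_i$ form a Poisson process of intensity $\kappa Z\e^{-\sqrt2y}\dd y$ for a constant $\kappa>0$, and the \emph{decorations} $\sum_j\delta_{d_i^j}$ are i.i.d.\ point measures with largest atom at $0$. Their law $\fD^1$ is the first member of a family $(\fD^\rho)_{\rho\ge1}$, obtained by conditioning on $M_t^0\ge\sqrt2\rho t$ \cite{BH15}. Berestycki, Brunet, Cortines and Mallein \cite{BBCM22} constructed these laws for $\rho>1$ backward in time from the rightmost particle. They deduced in particular the continuity of the positive function
\begin{equation}\label{eq:C}
C(\rho)=\rho\lim_{t\to\infty}t^{1/2}\e^{(\rho^2-1)t}\,\P(M^0_t\ge\sqrt2\rho t),\qquad\rho>1.
\end{equation}

In $\R^d$, Mallein \cite{Mal15} showed that the largest Euclidean norm is tight around $\sqrt2t+\frac{d-4}{2\sqrt2}\log t$, and Kim, Lubetzky and Zeitouni \cite{KLZ23} proved convergence in law. The derivative martingale was constructed as a measure on the sphere in \cite{SBM21}, and the extremal process was obtained in \cite{BKLMZ24}. See \cite{GMR26} for recent results on almost sure envelopes. The proofs of tightness and convergence rely on the fact that the norm is a Bessel process, or that only polynomially many directions matter at time $t$. Both facts fail in infinite dimension, where we know of no earlier result at this precision.

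Let $E$ be a real separable Banach space and $B$ a centred Brownian motion in $E$, so that $B_1$ is an arbitrary centred Gaussian vector. Passing to a closed subspace, we assume that its law has full support. Let $N:E\to\R$ be continuous, convex, positively homogeneous and not identically zero. The main examples are a norm, and the maximum of a function when $E$ is a space of continuous functions. For $\theta,\theta'$ in the dual $E^*$, put
\[
\cro{\theta,\theta'}=\E\big(\theta(B_1)\theta'(B_1)\big),\qquad|\theta|=\cro{\theta,\theta}^{1/2},\qquad R\theta=\E\big(\theta(B_1)B_1\big)\in E .
\]
We have $N=\max_{\theta\in K}\theta$, where $K=\{\theta\in E^*:\theta\le N\}$. We multiply $N$ by a constant so that $\max_K|\theta|=1$. The set of \emph{fastest directions} is
\[
S=\{\theta\in K:|\theta|=1\},
\]
which we also view as a subset of $E$ through the injection $R$.

Let $(X_t(u),u\in\cN_t)$ be the branching Brownian motion in $E$ whose particles move as $B$. For $s\le t$, $X_s(u)$ is the position of the ancestor of $u$ at time $s$. If $|\theta|=1$, then $\theta(X)$ is a standard branching Brownian motion on the line, and we call $Z(\theta)$ the limit of its derivative martingale. Set $M_t=\max_{u\in\cN_t}N(X_t(u))$ and
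\begin{equation}\label{eq:mt}
m_t=\frac1{\sqrt2}\log\E\Big(\sum_{u\in\cN_t}\e^{\sqrt2N(X_t(u))}\Big)-\frac3{2\sqrt2}\log t,\qquad
\cE_t=\sum_{u\in\cN_t}\delta_{\left(X_t(u)/(\sqrt2t),\;N(X_t(u))-m_t\right)} .
\end{equation}
The expectation in \eqref{eq:mt} equals $\e^t\E(\e^{\sqrt2N(B_t)})$. Finally, let $\mu_t$ be the law of $B_t/(\sqrt2t)$ given $N(B_t)>m_t$. Thus both $m_t$ and $\mu_t$ are computed from one Gaussian vector. Convergence in law of $\cE_t$ means that of $\cro{\cE_t,\phi}=\int\phi\,\dd\cE_t$ for every bounded continuous $\phi$ on $E\times\R$ that vanishes on some set $E\times(-\infty,y_0]$.

\begin{theorem}\label{thm:main}
For every $E$, $B$ and $N$ as above, the following statements hold.
\begin{enumerate}[label=(\roman*)]
\item The family $(M_t-m_t)_{t\ge1}$ is tight. Every sequence of times tending to infinity has a subsequence along which $\mu_t$ converges weakly, and every limit is carried by $S$.
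\item Suppose that $\mu_t\to\mu$ along a sequence of times tending to infinity. Then $Z(\mu)=\int Z(\theta)\mu(\dd\theta)$ is a.s.\ positive and finite, and along this sequence
\[
\cE_t\longrightarrow\sum_{i,j}\delta_{(\theta_i,\;y_i+d_i^j)}\quad\text{in law.}
\]
Given $Z(\cdot)$, the points $(\theta_i,y_i)$ form a Poisson process of intensity $\kappa Z(\theta)\mu(\dd\theta)\e^{-\sqrt2y}\dd y$, and the decorations are independent with law $\fD^1$. The constant $\kappa$ is that of \eqref{eq:1d}. In particular,
\[
\P(M_t-m_t\le y)\longrightarrow\E\exp\Big(-\tfrac{\kappa}{\sqrt2}Z(\mu)\e^{-\sqrt2y}\Big).
\]
\end{enumerate}
\end{theorem}

No regularity is assumed of the covariance or of $N$. In Section~\ref{sec:appl} we show that $\mu_t$ converges for Hilbert norms, for the $\ell^1$ norm with independent coordinates, and for the maximum of any continuous stationary Gaussian field on a torus. We also show that $M_t-m_t$ may fail to converge, so the subsequences cannot be removed in general. For the Euclidean norm on $\R^d$ we recover the convergence theorems of \cite{KLZ23,BKLMZ24}, by a different proof.

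The constant \eqref{eq:C} is universal in the same sense.

\begin{theorem}\label{thm:ld}
For every $E$, $B$ and $N$ as above and every $\rho>1$,
\[
\lim_{t\to\infty}\frac{\P(M_t>\sqrt2\rho t)}{\e^t\,\P(N(B_t)>\sqrt2\rho t)}=\sqrt{4\pi}\,C(\rho).
\]
\end{theorem}

Let us explain why Bramson's correction survives. On the line it comes from the barrier $\sqrt2s$, which particles cannot exceed by much. When there are many directions, the barrier in direction $\theta$ must be raised to $\sqrt2s+F_\theta(s)$. A precision $r$ on the direction costs an entropy $\log(1/\fm(\mathrm B(\theta,r)))$, where $\fm$ is a probability measure on directions, and causes an error of order $r^2s$. The function $F_\theta(s)$ is the minimum over $r$ of the sum of these two terms. The probability of staying below the barrier keeps its order of magnitude if Kolmogorov's test $\int^\infty F_\theta(s)s^{-3/2}\dd s<\infty$ holds. This integral is controlled by
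\[
\int_0^1\sqrt{\log(1/\fm(\mathrm B(\theta,r)))}\,\dd r ,
\]
and Talagrand's theorem \cite{Tal87} provides, for every continuous Gaussian process, a measure $\fm$ that makes it finite.

We use no second moment computation. The lower bounds come from an isoperimetric inequality. The upper bounds come from projecting the process on the direction of an extremal particle. The two bounds agree, including their constants.

Section~\ref{sec:back} applies the backward construction to prove the isoperimetric inequality and Theorem~\ref{thm:ld}. Section~\ref{sec:gauss} studies one Gaussian vector, Section~\ref{sec:barrier} builds the barrier, and Section~\ref{sec:proof} proves Theorem~\ref{thm:main}. Applications and open questions follow.

\section{Backward construction at the maximum}\label{sec:back}

We begin with conventions. Throughout, $W$ is a standard real Brownian motion, $\Phi$ is the distribution function of $W_1$, and $C$ without an argument is a constant that may change from line to line. We rescale the norm $\|\cdot\|$ of $E$, leaving $N$ unchanged, so that $\|\theta\|_*\le1/2$ on $K$, and we put
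\[
T=\{\theta\in E^*:|\theta|=1,\ \|\theta\|_*\le1\}.
\]
On the dual unit ball, the distance $|\theta-\theta'|$ induces the weak-$*$ topology, by dominated convergence and compactness. Hence $K$, $S$ and $T$ are compact, and $\theta\mapsto\theta(x)$ is uniformly continuous on them, uniformly for $x$ in a compact set. The map $R$ extends to a continuous injection into $E$ of the completion $\cH$ of $(E^*,|\cdot|)$, and $\theta(Rh)=\cro{\theta,h}$. Once $\theta\in T$ is fixed, we write $x^\perp=x-\theta(x)R\theta$. The processes $\theta(B)$ and $B^\perp$ are independent. We refer to \cite{Bog98} for these facts and for the inequalities of Borell and Ehrhard.

By the spinal decomposition at the maximum \cite[Lemma 2.1]{BBCM22},
\begin{equation}\label{eq:spine}
\P(M^0_t\in\dd y)=\e^t\,p_t(y)\,\P(W_t\in\dd y),
\end{equation}
where $p_t(y)$ is the probability that the spine is the rightmost particle at time $t$, given that it ends at $y$. Read backward in time, this is the probability that
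\[
W_\sigma-\tfrac\sigma tW_t-\tfrac\sigma ty+M^{(\sigma)}\le0
\]
for every atom $\sigma\le t$ of a Poisson process of rate $2$, the $M^{(\sigma)}$ being independent with the law of $M^0_\sigma$. In particular, \emph{$p_t$ is non-decreasing}.

The next lemma is a special case of Neeman's extension \cite{Nee14} of Borell's noise stability theorem \cite{Bor85}. It has a short proof by the same semigroup method, in which the monotonicity of $p_t$ supplies the required convexity.

\begin{lemma}\label{lem:iso}
Let $A\subset E$ be closed and convex, and let $y$ satisfy $\P(B_t\notin A)=\P(W_t>y)$. Then
\[
\P(\exists u\in\cN_t:X_t(u)\notin A)\ge\P(M^0_t>y).
\]
\end{lemma}

\begin{proof}
The set $A$ is a countable intersection of closed half-spaces. By monotone convergence it suffices to treat a finite intersection. We may therefore assume that $B$ is standard in $\R^n$ and that $A\ne\R^n$ is a polyhedron with non-empty interior.

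Define $\psi$ by $\P(x+B_r\in A)=\Phi(\psi(r,x)/\sqrt r)$. For a unit vector $v$, the derivative of this probability along $v$ is $r^{-1}\E(v\cdot B_r;\,x+B_r\in A)$. Among events of given probability, this is largest for a half-space, and so $|\nabla\psi|\le1$. The heat equation gives
\[
\partial_r\psi=\tfrac12\Delta\psi+\frac{\psi}{2r}\big(1-|\nabla\psi|^2\big).
\]
The function $V(r,y)=\P(M^0_r\le y)$ solves $\partial_rV=\frac12\partial_y^2V+V^2-V$. By \eqref{eq:spine}, $\e^{y^2/2r}\partial_yV$ is non-decreasing in $y$. Hence $w(r,x)=V(r,\psi(r,x))$ satisfies
\[
\partial_rw-\tfrac12\Delta w-w^2+w=\tfrac12\big(1-|\nabla\psi|^2\big)\Big(\partial_y^2V+\frac\psi r\,\partial_yV\Big)\ge0 .
\]
By It\^o's formula, $\prod_{u\in\cN_s}w(t-s,X_s(u))$ is a bounded supermartingale for $s<t$. Since $w(r,x)\ge\e^{-r}\P(x+B_r\in A)$, it tends to $1$ as $s\uparrow t$ when all particles end in the interior of $A$. The boundary of $A$ is negligible, so Fatou's lemma bounds the probability that all particles end in $A$ by $w(t,0)=V(t,y)$.
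\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ld}]
Let $\bar p_t(y)=\E(p_t(W_t)\mid W_t>y)$. This function is non-decreasing and $p_t\le\bar p_t$. By \eqref{eq:C} and \eqref{eq:spine}, $\bar p_t(\sqrt2\rho't)\to\sqrt{4\pi}\,C(\rho')$ for every $\rho'>1$.

Define $y_t$ by $\P(W_t>y_t)=\P(N(B_t)>\sqrt2\rho t)$. Gaussian concentration gives $y_t\ge\sqrt2\rho t-C\sqrt t$. By Lemma~\ref{lem:iso}, the ratio in the theorem is at least $\bar p_t(y_t)$. Its lower limit is thus at least $\sqrt{4\pi}\,C(\rho')$ for every $\rho'\in(1,\rho)$.

For the upper bound, choose measurably $\vartheta_x\in K$ with $\vartheta_x(x)=N(x)$. A particle at $x$ that maximises $N$ also maximises $\vartheta_x$. The bridge of the spine and the subtrees grafted on it are independent of its endpoint. Hence the spinal decomposition bounds the ratio by
\[
\E\Big(p_t\big(N(B_t)/|\vartheta_{B_t}|\big)\Bigm|N(B_t)>\sqrt2\rho t\Big).
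\]
Let $\rho'>\rho$. On the conditioning event, the argument of $p_t$ can exceed $\sqrt2\rho't$ only if $\max_T\theta(B_t)>\sqrt2\rho't$, or if $\vartheta(B_t)>\sqrt2\rho t$ for some $\vartheta\in K$ with $|\vartheta|\le1/2$. These events have probability at most $\e^{-\rho'^2t+C\sqrt t}$ and $\e^{-4\rho^2t+C\sqrt t}$. Both are negligible compared with $\P(N(B_t)>\sqrt2\rho t)\ge\P(W_t>\sqrt2\rho t)$. The upper limit is therefore at most $\sqrt{4\pi}\,C(\rho')$. We conclude by the continuity of $C(\cdot)$ \cite[Theorem 1.1]{BBCM22}.
\end{proof}

\section{A Gaussian vector conditioned on a large value}\label{sec:gauss}

We shall often use that, uniformly for $|\beta|$ bounded by a given $o(\sqrt t)$,
\begin{equation}\label{eq:mills}
\P(W_t>\sqrt2t+\beta)\sim(4\pi t)^{-1/2}\e^{-t-\sqrt2\beta}.
\end{equation}
The first lemma is a classical use of Ehrhard's inequality, see \cite{Lif95}.

\begin{lemma}\label{lem:tail}
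Uniformly for $|y|\le3\log t$, we have $\P(N(B_t)>m_t+y)\sim(4\pi)^{-1/2}\,t\,\e^{-t-\sqrt2y}$.
\end{lemma}

\begin{proof}
Let $q$ be the non-decreasing function such that $q(W_1)$ has the law of $N(B_1)$. Ehrhard's inequality says that $s\mapsto\Phi^{-1}(\P(N(B_1)\le s))$ is concave, so $q$ is convex. Since $N\ge\theta$ for $\theta\in S$, we have $q(r)\ge r$. Since $N(x+Rh)\le N(x)+|h|$, Borell's isoperimetric inequality gives $q(r)\le q(0)+r$ for $r\ge0$. Thus $D(r)=q(r)-r$ is convex, non-negative and bounded on $\R_+$. It is therefore non-increasing and convergent, and $rD'(r)\to0$. For $\lambda>0$,
\[
\E\big(\e^{\lambda N(B_1)}\big)=\E\big(\e^{\lambda q(W_1)};W_1\le\lambda/4\big)+\e^{\lambda^2/2}\,\E\big(\e^{\lambda D(\lambda+W_1)};W_1>-3\lambda/4\big).
\]
The first term is at most $\e^{\lambda^2/4+\lambda q(0)}$. In the second, $\lambda|D(\lambda+W_1)-D(\lambda)|\le\lambda|D'(\lambda/4)||W_1|=o(1)|W_1|$. The sum is thus equivalent to $\e^{\lambda^2/2+\lambda D(\lambda)}$ as $\lambda\to\infty$. With $\lambda=\sqrt{2t}$ we get $m_t=m^0_t+\sqrt tD(\sqrt{2t})+o(1)$. Using $rD'(r)\to0$ again,
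\[
\sqrt t\,q\big((m_t^0+y)/\sqrt t\big)=m_t+y+o(1)\qquad\text{uniformly for }|y|\le4\log t .
\]
As $N(B_t)$ has the law of $\sqrt t\,q(W_t/\sqrt t)$, the lemma follows from \eqref{eq:mills}.
\end{proof}

The second lemma follows an argument of Talagrand \cite{Tal84}.

\begin{lemma}\label{lem:shape}
There are $\delta_t\to0$ with $\delta_t\ge t^{-1/4}$, and compact sets $Q_t$ with $\P(B_t\notin Q_t)\le t^{-10}\e^{-t}$ for large $t$, such that each $x\in Q_t$ can be written
\[
x=Rh+x',\qquad|h|\le\sqrt2t+\delta_t\sqrt t,\qquad\|x'\|\le\delta_t\sqrt t .
\]
\end{lemma}

\begin{proof}
Fix $\delta>0$. Write $B_1=\sum_ig_iRe_i$, with $(e_i)$ an orthonormal basis of $\cH$ and $(g_i)$ independent standard Gaussian variables. The series converges a.s.\ in $E$. Choose $n$ such that $B'=\sum_{i>n}g_iRe_i$ satisfies $\P(\|B'\|\le\delta)\ge1/2$. By Borell's inequality, with probability at least $\Phi(r)$ there is $h'$ orthogonal to $e_1,\dots,e_n$ with $|h'|\le r$ and $\|B'-Rh'\|\le\delta$. Hence $\inf\{|h|^2:\|B_1-Rh\|\le\delta\}$ is stochastically dominated by a $\chi^2$ variable with $n+1$ degrees of freedom. It is at least $(\sqrt{2t}+\delta)^2$ with probability $O(t^n\e^{-t-\delta\sqrt{2t}})=o(t^{-10}\e^{-t})$. It remains to scale by $\sqrt t$, let $\delta$ decrease slowly with $t$, and use inner regularity.
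\end{proof}

For $x\in Q_t$ and $\vartheta\in K\cup T$ we have
\begin{equation}\label{eq:linear}
\vartheta(x)\le|\vartheta|\sqrt2t+2\delta_t\sqrt t .
\end{equation}
We call $\theta\in T$ \emph{active at} $x\in Q_t$ if $\theta(x)\ge\sqrt2t-\delta_t\sqrt t$. In that case $\cro{\theta,h}\ge\sqrt2t-2\delta_t\sqrt t$, and expanding the square gives
\begin{equation}\label{eq:active}
|h-\sqrt2t\,\theta|^2\le C\delta_tt^{3/2}.
\end{equation}
Consequently $\|x/(\sqrt2t)-R\theta\|=o(1)$, and two directions active at the same point are at distance $o(1)$. Both estimates are uniform.

\subsection{Reduction to finitely many directions}

The definition of $m_t$ gives $m_t\ge m^0_t$. Lemma~\ref{lem:tail} shows that $\{N>m_t\}$ meets $Q_t$, so $m_t\le\sqrt2t+2\delta_t\sqrt t$ by \eqref{eq:linear}. Also by \eqref{eq:linear}, every $\vartheta\in K$ with $|\vartheta|<1-3\delta_t/\sqrt t$ satisfies $\vartheta\le m_t-\delta_t\sqrt t$ on $Q_t$, for large $t$. Among the other elements of $K$, choose a finite set $K_t$ whose maximum approximates theirs within $1/t$ on $Q_t$. Define
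\[
f_t(x)=\max_{\vartheta\in K_t}\frac{\vartheta(x)-m_t}{|\vartheta|}=\max_{\theta\in T_t}y^\theta(x),\qquad y^\theta(x)=\theta(x)-\sqrt2t-\beta_\theta .
\]
Here $T_t=\{\vartheta/|\vartheta|:\vartheta\in K_t\}$ is a finite subset of $T$, and $|\beta_\theta|\le C\delta_t\sqrt t$. By compactness of $K$, all points of $T_t$ are within $o(1)$ of $S$. Since $|\vartheta|=1-o(t^{-1/2})$ on $K_t$,
\begin{equation}\label{eq:clip}
f_t\text{ and }N-m_t\text{, both truncated to }[-3\log t,3\log t]\text{, differ by }o(1)\text{ uniformly on }Q_t.
\end{equation}

Let $\theta^*(x)\in T_t$ be the maximiser in $f_t(x)$, with ties broken in a fixed order. Adding $rR\theta$ to $x$, with $r>0$, raises $y^\theta$ by $r$ and every other $y^{\theta'}$ by less than $r$. Therefore
\begin{equation}\label{eq:mono}
\theta^*(x)=\theta\quad\Longrightarrow\quad\theta^*(x+rR\theta)=\theta\ \text{ for all }r\ge0 .
\end{equation}
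For $\theta\in T_t$ we set
\[
n_\theta=t^{-3/2}\e^{-\sqrt2\beta_\theta},\qquad
\cC_\theta=\big\{x:\theta^*\big(x^\perp+(\sqrt2t+\beta_\theta+\log t)R\theta\big)=\theta\big\}.
\]
Membership of $\cC_\theta$ depends only on $x^\perp$, and by \eqref{eq:mono},
\begin{equation}\label{eq:cyl}
\{\theta^*=\theta,\ f_t\le\log t\}\subset\cC_\theta,\qquad
\cC_\theta\cap\{y^\theta>\log t\}\subset\{\theta^*=\theta,\ f_t>\log t\}.
\end{equation}

\begin{lemma}\label{lem:dir}
The assertions on $\mu_t$ in Theorem~\ref{thm:main}(i) hold. Suppose that $\mu_t\to\mu$ along a sequence. Fix $L\ge0$ and $x\in E$, and put $z(\theta)=\sqrt2L-\theta(x)$ and $\xi=x+B_{t-L}$. Then along this sequence, for every $y\in\R$ and every continuous $g\ge0$ on $T$,
\begin{gather}
\sqrt{4\pi}\,t^{-1}\e^{t-L}\,\P(f_t(\xi)>y)\longrightarrow\e^{-\sqrt2y}\int\e^{-\sqrt2z}\,\dd\mu,\label{eq:first}\\
\limsup\sum_{\theta\in T_t}n_\theta\,\P(\xi\in\cC_\theta)\,g(\theta)\le\int g\,\dd\mu .\label{eq:weights}
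\end{gather}
\end{lemma}

\begin{proof}
Let $\pi_\theta(y)=\P(\theta^*(B_t)=\theta\mid y^\theta(B_t)>y)$. This is non-decreasing in $y$, by \eqref{eq:mono} and the independence of $\theta(B_t)$ and $B_t^\perp$. By \eqref{eq:mills}, uniformly in $\theta\in T_t$ and $|y|\le2\log t$,
\begin{equation}\label{eq:factor}
\P\big(\theta^*(B_t)=\theta,\ f_t(B_t)>y\big)=(1+o(1))(4\pi)^{-1/2}\,t\,\e^{-t-\sqrt2y}\,n_\theta\pi_\theta(y).
\end{equation}
Summing over $\theta$ and using Lemma~\ref{lem:tail} with \eqref{eq:clip}, we find that $\sum_\theta n_\theta\pi_\theta(y)\to1$ uniformly in this range. Comparing the two ends of the range and using monotonicity,
\begin{equation}\label{eq:tv}
\sum_{\theta\in T_t}n_\theta\sup_{|y|\le2\log t}|\pi_\theta(y)-\pi_\theta(0)|\longrightarrow0 .
\end{equation}

Up to $o(1)$ in total variation, $\nu_t=\sum_\theta n_\theta\pi_\theta(0)\delta_\theta$ is the law of $\theta^*(B_t)$ given $f_t(B_t)>0$. By Lemma~\ref{lem:tail} and \eqref{eq:clip}, the same holds given $N(B_t)>m_t$. Under this conditioning, $\theta^*(B_t)$ is active at $B_t$ with probability tending to $1$, and then $B_t/(\sqrt2t)=R\theta^*(B_t)+o(1)$. Since $T$ is compact and $T_t$ is within $o(1)$ of $S$, this proves the assertions on $\mu_t$. It also shows that $\mu_t\to\mu$ implies $\nu_t\to\mu$.

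Now realise $\xi$ as $x+\sqrt{1-L/t}\,B_t$, and put $\Delta(\theta)=\theta(x)-L/\sqrt2$. On $\{B_t\in Q_t\}$, the difference $\theta(\xi)-\theta(B_t)$ is bounded uniformly over $T$, and it equals $\Delta(\theta)+o(1)$ when $\theta$ is active at $B_t$. If either $f_t(\xi)$ or $f_t(B_t)$ exceeds $-2\log t$, then $\theta^*(\xi)$ and $\theta^*(B_t)$ are both active at $B_t$. In that case
\[
|\theta^*(\xi)-\theta^*(B_t)|=o(1),\qquad f_t(\xi)=f_t(B_t)+\Delta(\theta^*(B_t))+o(1).
\]
Let $|y_t|\le\log t$. We apply \eqref{eq:factor} and \eqref{eq:tv} at the levels $y_t-\Delta(\theta)\pm o(1)$. Since $\e^{\sqrt2\Delta-L}=\e^{-\sqrt2z}$, we obtain
\begin{equation}\label{eq:star}
\sqrt{4\pi}\,t^{-1}\e^{t-L+\sqrt2y_t}\,\E\big(g(\theta^*(\xi));f_t(\xi)>y_t\big)\longrightarrow\int g\,\e^{-\sqrt2z}\,\dd\mu .
\end{equation}
This contains \eqref{eq:first}. For $y_t=\log t$, independence, \eqref{eq:cyl} and \eqref{eq:mills} show that the left side of \eqref{eq:star} is at least $(1+o(1))\sum_\theta n_\theta\P(\xi\in\cC_\theta)g(\theta)\e^{-\sqrt2z(\theta)}$. Replacing $g$ by $g\e^{\sqrt2z}$ gives \eqref{eq:weights}.
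\end{proof}

\section{Construction of a barrier from a majorizing measure}\label{sec:barrier}

The Gaussian process $(\theta(B_1))_{\theta\in T}$ has continuous paths on the compact set $T$, whose distance is the canonical one. We can thus apply the following result, in which $\mathrm B(\theta,r)$ denotes a closed ball.

\begin{thm}[Talagrand \cite{Tal87}, see also {\cite[Chapter 12]{LT91}}]\label{thm:tal}
Let a centred Gaussian process have a.s.\ continuous paths on a set $T$ that is compact for its canonical distance. Then there is a probability measure $\fm$ on $T$ such that
\[
\lim_{\epsilon\to0}\ \sup_{\theta\in T}\int_0^\epsilon\sqrt{\log(1/\fm(\mathrm B(\theta,r)))}\,\dd r=0 .
\]
\end{thm}

We fix such a measure and define, for $\theta\in T$,
\[
\ell_k(\theta)=1+k+\log\frac1{\fm(\mathrm B(\theta,2^{-k}))},\qquad F_\theta(s)=\min_{k\ge0}\big(\ell_k(\theta)+4^{-k}s\big).
\]
By Theorem~\ref{thm:tal}, each $\ell_k$ is bounded on $T$, and $\sup_\theta\sum_{k>j}2^{-k}\sqrt{\ell_k(\theta)}\to0$ as $j\to\infty$. The function $F_\theta$ is concave and increasing, with $1\le F_\theta(0)\le C$ and $F'_\theta\le1$. It satisfies Kolmogorov's test, uniformly in $\theta$.

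\begin{lemma}\label{lem:test}
The quantity $J_L=\sup_{\theta\in T}\int_L^\infty F_\theta(s)s^{-3/2}\dd s$ is finite for $L\ge1$ and tends to $0$ as $L\to\infty$.
\end{lemma}

\begin{proof}
The times $s_k=4^k\ell_k(\theta)$ increase to infinity. On $[s_k,s_{k+1}]$ we have $F_\theta(s)\le2\cdot4^{-k}s$. Hence
\[
\int_{s_j}^\infty F_\theta(s)s^{-3/2}\dd s\le\sum_{k\ge j}4\cdot4^{-k}\sqrt{s_{k+1}}=16\sum_{k>j}2^{-k}\sqrt{\ell_k(\theta)} .
\]
For each $j$, the time $s_j$ is bounded uniformly in $\theta$, and the lemma follows.
\end{proof}

Set $H(s,x)=\int_T\e^{\sqrt2\theta(x)-2s}\fm(\dd\theta)$. Then $\sum_{u\in\cN_s}H(s,X_s(u))$ is a non-negative martingale of mean $1$. So, for $A\ge0$, the event
\[
G_A=\{H(s,X_s(u))\le\e^A\text{ for all }s\ge0,\ u\in\cN_s\}
\]
has probability at least $1-\e^{-A}$. We now turn this single constraint into a barrier in each direction. Fix $\theta\in T$, let $\bar\theta_k$ be the barycentre of $\fm$ conditioned on $\mathrm B(\theta,2^{-k})$, and write
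\[
\bar\theta_k=\alpha_k\theta-\eta_k,\qquad\cro{\eta_k,\theta}=0 .
\]
Since $\cro{\theta',\theta}=1-|\theta'-\theta|^2/2$ on $T$, we have $1-4^{-k}/2\le\alpha_k\le1$. Moreover $|\eta_k|\le2^{-k}$, $\|\eta_k\|_*\le2$ and $\eta_k(x)=\eta_k(x^\perp)$.

\begin{lemma}\label{lem:barrier}
Let $A,\Gamma,\gamma,s\ge0$. Suppose that $H(s,x)\le\e^A$ and that
\begin{equation}\label{eq:transverse}
\eta_k(x)\le\Gamma+k+2\cdot4^{-k}s+\gamma s/2\qquad\text{for all }k\ge0 .
\end{equation}
Then $\theta(x)-\sqrt2s\le2(A+\Gamma)+6F_\theta(s)+\gamma s$.
\end{lemma}

\begin{proof}
Jensen's inequality gives $H(s,x)\ge\fm(\mathrm B(\theta,2^{-k}))\,\e^{\sqrt2\bar\theta_k(x)-2s}$. Hence $\bar\theta_k(x)\le\sqrt2s+A+\ell_k(\theta)-k$, and
\[
\alpha_k\big(\theta(x)-\sqrt2s\big)\le\sqrt2(1-\alpha_k)s+A+\ell_k(\theta)-k+\eta_k(x)\le A+\Gamma+3\big(\ell_k(\theta)+4^{-k}s\big)+\gamma s/2 .
\]
We use $\alpha_k\ge1/2$ and minimise over $k$.
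\end{proof}

Condition \eqref{eq:transverse} costs little. Since $|\eta_k|^2\le4^{-k}$, the formula for the maximum of a Brownian motion with negative drift shows that
\begin{equation}\label{eq:Gamma}
\Gamma=\sup_{k\ge0,\,s\ge0}\big(\eta_k(B_s)-4^{-k}s-k\big)\qquad\text{satisfies}\qquad\P(\Gamma>r)\le\sum_{k\ge0}\e^{-2(r+k)}\le2\e^{-2r}.
\end{equation}
The same bound holds with the bridge $B_s-\frac stB_t$, $s\le t$, in place of $B_s$, because this bridge has the law of $(1-s/t)B_{st/(t-s)}$.

We need the following ballot estimate. Results of this kind go back to Uchiyama \cite{Uch80}. We prove it in the appendix, since uniformity in $\theta$ matters here.

\begin{lemma}\label{lem:ballot}
Let $\theta\in T$, $a\ge0$, $1\le L\le r$ and $0\le\gamma\le r^{-1/2}$. Define
\[
O=\{W_s\le a+6F_\theta(s)+\gamma s\text{ for all }s\le r\},\qquad O'=O\cap\{W_s\ge0\text{ for some }s\in[L,r]\}.
\]
Then, with $C$ independent of all these parameters,
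\[
\sqrt r\,\P(O)+\E\big((W_r)_-;O\big)\le C(1+a),\qquad\E\big((W_r)_-;O'\big)\le C(1+a)^2\big(J_L+\gamma\sqrt r\big).
\]
\end{lemma}

Our first use of the barrier is to integrate the derivative martingale over directions, as was done in \cite{SBM21} for the uniform measure on a finite-dimensional sphere. For $v\in\cN_r$ and $\theta\in T$, write
\[
z_v(\theta)=\sqrt2r-\theta(X_r(v)),\qquad\zeta_v=(z_v)_+\e^{-\sqrt2z_v},\qquad\Lambda_r=\sum_{v\in\cN_r}\e^{-\sqrt2z_v},\qquad Z_r=\sum_{v\in\cN_r}\zeta_v .
\]
For fixed $\theta$, $\min_vz_v(\theta)\to\infty$ a.s., and so $Z_r(\theta)\to Z(\theta)$ a.s. We take the lower limit along the integers as a jointly measurable version of $Z(\theta)$.

\begin{lemma}\label{lem:Z}
For every probability measure $\mu$ on $T$, we have $0<Z(\mu)<\infty$ a.s. Moreover $\int\Lambda_r\,\dd\mu$ and $\int|Z_r-Z|\,\dd\mu$ tend to $0$ in probability as $r\to\infty$.
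\end{lemma}

\begin{proof}
Fix $\theta$, and apply the many-to-one formula with weights $\e^{-\sqrt2z_v(\theta)}$. The path $\theta(X_s(v))-\sqrt2s$ becomes $W$, while $X^\perp(v)$ becomes an independent copy of $B^\perp$. On $G_A$, Lemma~\ref{lem:barrier} forces the event $O$ with $\gamma=0$ and $a=2(A+\Gamma)$, where $\Gamma$ is as in \eqref{eq:Gamma} and independent of $W$. Let $Z_r^L(\theta)$ be the part of $Z_r(\theta)$ coming from particles with $\theta(X_s(v))<\sqrt2s$ on $[L,r]$. Lemma~\ref{lem:ballot} gives, uniformly in $\theta$,
\[
\E(\Lambda_r(\theta);G_A)\le C_Ar^{-1/2},\qquad\E(Z_r(\theta);G_A)\le C_A,\qquad\E(Z_r(\theta)-Z^L_r(\theta);G_A)\le C_AJ_L .
\]
The truncated derivative martingale $(Z_r^L(\theta))_{r\ge L}$ converges in $L^1$ \cite{Kyp04}, and its law does not depend on $\theta$. By the last bound and Fatou's lemma,
\[
\limsup_{r\to\infty}\ \sup_{\theta\in T}\E\big(|Z_r(\theta)-Z(\theta)|;G_A\big)\le2C_AJ_L .
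\]
Let $L\to\infty$, integrate against $\mu$, and let $A\to\infty$. This proves everything except positivity, which follows from Fubini's theorem since $Z(\theta)>0$ a.s.\ for each $\theta$.
\end{proof}

\section{Convergence of the extremal process}\label{sec:proof}

We first state the one-dimensional results that we use. Fix $y_0\in\R$. Let $\phi$ be either $\phi_\infty=\infty\cdot\mathbf 1_{(y_0,\infty)}$, or a non-zero bounded continuous non-decreasing function vanishing on $(-\infty,y_0]$. With $\sum_j\delta_{d^j}$ of law $\fD^1$, put
\[
U_\phi(t,z)=\E\Big(1-\e^{-\sum_{u\in\cN_t}\phi(Y_t(u)-\sqrt2t-z)}\Big),\qquad
c(\phi)=\kappa\int_\R\E\Big(1-\e^{-\sum_j\phi(y+d^j)}\Big)\e^{-\sqrt2y}\dd y .
\]
We write $c_\infty=c(\phi_\infty)=\frac\kappa{\sqrt2}\e^{-\sqrt2y_0}$.

\begin{thm}[Bramson \cite{Bra83}; Arguin, Bovier and Kistler \cite{ABK12,ABK13}]\label{thm:1d}\leavevmode
\begin{enumerate}[label=(\alph*)]
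\item $\P(M^0_t>m^0_t+z)$ converges uniformly in $z$ to a continuous function $\omega(z)$, and $\omega(z)\sim\frac\kappa{\sqrt2}z\e^{-\sqrt2z}$ as $z\to\infty$. For large $t$ and all $z$, this probability is at most $C(1+z_+)\e^{-\sqrt2z}$.
\item Uniformly for $z/\sqrt t$ in a compact subset of $(0,\infty)$, we have $U_\phi(t,z)\sim c(\phi)\,z\,t^{-3/2}\e^{-\sqrt2z-z^2/2t}$.
\end{enumerate}
\end{thm}

Part (b) is Bramson's approximation of Fisher-KPP solutions ahead of the front \cite[Proposition 8.3]{Bra83}, in the explicit form given in \cite{ABK13}. The constant in it is the tail constant of the limiting wave, which by \eqref{eq:1d} is $1-\E\exp(-c(\phi)Z\e^{-\sqrt2z})$. Part (a) implies that, for large $t$ and all $z$,
\begin{equation}\label{eq:Ubound}
U_\phi(t,z)\le U_{\phi_\infty}(t,z)\le C(z_++\log t)\,t^{-3/2}\e^{-\sqrt2z}.
\end{equation}

From now on, $t$ runs along a sequence for which $\mu_t\to\mu$. We write $o_\P(1)$ for a quantity that tends to $0$ in probability when first $t\to\infty$ and then $L\to\infty$ along the integers. For $u\in\cN_t$, let $\theta_u=\theta^*(X_t(u))$, $y_u=f_t(X_t(u))$ and $y_u^\theta=y^\theta(X_t(u))$. We consider test functions on $T\times\R$ of the form
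\begin{equation}\label{eq:class}
\phi(\theta,y)=\sum_{j=1}^ng_j(\theta)\phi_j(y),
\end{equation}
where the $g_j$ are continuous and positive, and the $\phi_j$ are non-zero, bounded, continuous, non-decreasing and vanish on $(-\infty,y_0]$. Write $u\succ v$ if $u\in\cN_t$ descends from $v$, and let $(\cF_s)$ be the natural filtration. For $v\in\cN_L$, define
\[
\Sigma_v=\sum_{u\succ v}\phi(\theta_u,y_u),\qquad\Xi^1_v=1-\e^{-\Sigma_v},\qquad\Xi^2_v=\e^{-\Sigma_v}\ind{\exists u\succ v:\,y_u>y_0},\qquad P^i_v=\E(\Xi_v^i\mid\cF_L).
\]
The sum $\Xi^1_v+\Xi^2_v$ is the indicator that some $u\succ v$ has $y_u>y_0$. We bound $P_v^1+P_v^2$ from below, and each of the two terms from above.

\subsection{Lower bound by isoperimetry}

\begin{lemma}\label{lem:lower}
We have $\sum_{v\in\cN_L}(P^1_v+P^2_v)\ge c_\infty Z(\mu)-o_\P(1)$ and $\max_{v\in\cN_L}\int\zeta_v\,\dd\mu=o_\P(1)$.
\end{lemma}

\begin{proof}
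Let $\lambda_v=\int\e^{-\sqrt2z_v}\dd\mu$. Apply Lemma~\ref{lem:iso} at time $t-L$ to the convex set $\{x:f_t(X_L(v)+x)\le y_0\}$. By \eqref{eq:first} and \eqref{eq:mills}, the corresponding level is $m^0_{t-L}+y_0+2^{-1/2}\log(1/\lambda_v)+o(1)$. Hence
\[
\liminf_{t\to\infty}\,(P_v^1+P_v^2)\ge\omega\big(y_0+2^{-1/2}\log(1/\lambda_v)\big).
\]
The right side is equivalent to $c_\infty2^{-1/2}\lambda_v\log(1/\lambda_v)$ as $\lambda_v\to0$, and $\max_v\lambda_v\le\int\Lambda_L\dd\mu=o_\P(1)$ by Lemma~\ref{lem:Z}. The function equal to $x\log(1/x)$ on $[0,1/\e]$ and to $1/\e$ afterwards is concave, and it dominates $x\log_+(1/x)$. So, when $\lambda_v\le1/\e$, Jensen's inequality gives
\[
2^{-1/2}\lambda_v\log(1/\lambda_v)\ge\int\zeta_v\,\dd\mu .
\]
This proves the second claim. The first follows by summing over $v$ and using Lemma~\ref{lem:Z} again.
\end{proof}

\subsection{Upper bound by projection}

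Fix $\epsilon\in(0,1)$. Put $\phi_\theta=(1-\epsilon)\phi(\theta,\cdot)$ and
\[
U^1_\theta=U_{\phi_\theta},\qquad U^2_\theta=U_{\phi_\infty}-U_{\phi_\theta},\qquad c^1(\theta)=c(\phi_\theta),\qquad c^2(\theta)=c_\infty-c(\phi_\theta).
\]
Given $\lambda>1$, we have $\phi_{\theta'}\le\lambda\phi_\theta$ whenever $|\theta-\theta'|$ is small enough. By concavity of $1-\e^{-s}$, this implies $U^1_{\theta'}\le\lambda U^1_\theta$ and $c^1(\theta')\le\lambda c^1(\theta)$. Hence $c^1$ and $c^2$ are continuous, and Theorem~\ref{thm:1d}(b) holds for $\phi_\theta$ uniformly in $\theta\in T$.

\begin{lemma}\label{lem:upper}
For $i=1,2$, we have
\[
\sum_{v\in\cN_L}\Big(P^i_v-\frac1{1-\epsilon}\int c^i\zeta_v\,\dd\mu\Big)_+=o_\P(1).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: good events.} Fix $A\ge0$. We work on the $\cF_L$-measurable event that $H\le\e^A$ along all trajectories up to time $L$, which has probability at least $1-\e^{-A}$. For $v\in\cN_L$, let $G(v)$ be the event that $H\le\e^A$ along all trajectories issued from $v$, and that $X_t(u)\in Q_t$ and $y_u\le\log t$ for every $u\succ v$. By Doob's inequality, the first condition fails with conditional probability at most $H(L,X_L(v))$. These bounds sum to $\int\Lambda_L\,\dd\fm=o_\P(1)$. By Lemmas~\ref{lem:tail} and~\ref{lem:shape} and by \eqref{eq:clip}, the expected number of particles violating the other conditions is $O(t^{1-\sqrt2})$. Therefore $\sum_v\P(G(v)^c\mid\cF_L)=o_\P(1)$.

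\smallskip
\emph{Step 2: projection.} Let $\theta\in T_t$, and let $u\in\cN_t$ have ancestor $w$ at time $t/2$. Let $\chi(s)=(1-\e^{-s})/s$, with $\chi(0)=1$; this function is decreasing. Set $\Sigma_w^\theta=\sum_{u'\succ w}\phi_\theta(y^\theta_{u'})$ and
\[
\psi^{1,\theta}_u=\phi_\theta(y_u^\theta)\,\chi(\Sigma_w^\theta),\qquad
\psi^{2,\theta}_u=\e^{-\Sigma_w^\theta}\,\ind{y_u^\theta=\max_{u'\succ w}y_{u'}^\theta>y_0}.
\]
These weights depend only on the genealogy and on $\theta(X)$, and they vanish unless $y_u^\theta>y_0$. The maximum is a.s.\ attained only once, so
\begin{equation}\label{eq:psi}
\E\Big(\sum_{u\succ w}\psi_u^{i,\theta}\Bigm|\cF_{t/2}\Big)=U^i_\theta\big(t/2,\,z_w(\theta)+\beta_\theta\big).
\end{equation}

Suppose that $G(v)$ holds and $u'\succ v$. If $y^\theta_{u'}>y_0$, then $\theta$ and $\theta_{u'}$ are both active at $X_t(u')$, hence at distance $o(1)$. Since also $y_{u'}\ge y_{u'}^\theta$, we get $\phi(\theta_{u'},y_{u'})\ge\phi_\theta(y^\theta_{u'})$ for $t$ large. This inequality is trivial if $y^\theta_{u'}\le y_0$. Thus $\Sigma_v\ge\Sigma_w^\theta$ for every $\theta\in T_t$ and every descendant $w\in\cN_{t/2}$ of $v$.

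Now $\Xi_v^1=\sum_{u\succ v}\phi(\theta_u,y_u)\chi(\Sigma_v)$. For $\Xi_v^2$, note that the particle $u\succ v$ with the largest $y_u$ also maximises $y^{\theta_u}$ among the descendants of $v$. With \eqref{eq:cyl}, we obtain in both cases that on $G(v)$,
\begin{equation}\label{eq:proj}
(1-\epsilon)\,\Xi^i_v\le\sum_{\theta\in T_t}\sum_{u\succ v}\ind{X_t(u)\in\cC_\theta}\,\psi_u^{i,\theta}\le I_v+I'_v .
\end{equation}
Here $I_v$ is the part of the double sum in which $\theta(X_s(u))<\sqrt2s$ for all $s\in[L,t/2]$. The term $I'_v$ is the part in which this condition fails, $X_t(u)\in Q_t$, and $H(s,X_s(u))\le\e^A$ for all $s\le t/2$. We now estimate $I_v$ and $I'_v$ without restricting to the good events.

\smallskip
\emph{Step 3: paths below the line.} Condition on $\cF_L$. Write $z=z_v(\theta)$, $\xi=X_L(v)+B_{t-L}$ and $r=t/2-L$. Given also the genealogy and $\theta(X)$, the event $X_t(u)\in\cC_\theta$ has probability $\P(\xi\in\cC_\theta)$. We use \eqref{eq:psi}, the many-to-one formula, and the relation between Brownian motion killed at $0$ and the three-dimensional Bessel process $\mathcal R$ started at $z_+$. This gives
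\[
\E(I_v\mid\cF_L)=\sum_{\theta\in T_t}\P(\xi\in\cC_\theta)\,\zeta_v(\theta)\,\E\Big(\mathcal R_r^{-1}\e^{\sqrt2\mathcal R_r}\,U_\theta^i(t/2,\mathcal R_r+\beta_\theta)\Big).
\]
By \eqref{eq:Ubound}, the last integrand is at most $Cn_\theta(1+\sqrt t/\mathcal R_r)$, and $\sqrt t/\mathcal R_r$ is bounded in $L^2$. When $\mathcal R_r/\sqrt t$ lies in a compact subset of $(0,\infty)$, Theorem~\ref{thm:1d}(b) and $\beta_\theta=o(\sqrt t)$ show that the integrand equals
\[
n_\theta\big(2^{3/2}c^i(\theta)\,\e^{-\mathcal R_r^2/t}+o(1)\big).
\]
As $z$ is bounded over $T$, we have $\E(\e^{-\mathcal R_r^2/t})\to2^{-3/2}$ uniformly in $\theta$. The expectation is thus $n_\theta(c^i(\theta)+o(1))$, uniformly in $\theta$. By \eqref{eq:weights},
\begin{equation}\label{eq:main}
\limsup_{t\to\infty}\E(I_v\mid\cF_L)\le\int c^i\zeta_v\,\dd\mu\qquad\text{a.s.}
\end{equation}

\smallskip
\emph{Step 4: paths that reach the line.} Let $(\theta,u)$ contribute to $I'_v$. Then $\theta$ is active at $X_t(u)=Rh+x'$. Since $\cro{\eta_k,\theta}=0$, \eqref{eq:active} gives, for all $k$,
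\[
\eta_k(X_t(u))\le2^{-k}|h-\sqrt2t\,\theta|+2\delta_t\sqrt t\le4^{-k}t+C\delta_t\sqrt t .
\]
Let $\Gamma_u$ be the variable \eqref{eq:Gamma} computed from the bridge $X_s(u)-\frac stX_t(u)$. Adding the linear part to this bridge, we see that $X_s(u)$ satisfies \eqref{eq:transverse} with $\Gamma=\Gamma_u$ and $\gamma=2C\delta_t/\sqrt t$. By Lemma~\ref{lem:barrier}, the path $\theta(X_s(u))-\sqrt2s$ belongs to the event $O'$ of Lemma~\ref{lem:ballot}, with $r=t/2$ and $a=2(A+\Gamma_u)$.

We keep only this condition and $X_t(u)\in\cC_\theta$. Given the genealogy and $\theta(X)$, the variables $\Gamma_u$ and $X_t(u)^\perp$ are independent, being functions of the bridge and of the endpoint of a copy of $B^\perp$. We may therefore factor out $\P(B_t\in\cC_\theta)$ and replace each $\Gamma_u$ by one independent variable $\Gamma$ of the same law. The remaining condition depends on $u$ only through its ancestor at time $t/2$. Then \eqref{eq:psi}, \eqref{eq:Ubound} and the many-to-one formula yield
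\[
\E\Big(\sum_{v\in\cN_L}I'_v\Big)\le C\sum_{\theta\in T_t}n_\theta\,\P(B_t\in\cC_\theta)\,\E\big((W_{t/2})_-+\delta_t\sqrt t\,;\,O'\big).
\]
By Lemma~\ref{lem:ballot} and \eqref{eq:Gamma}, the last expectation is at most $C_A(J_L+\delta_t)$. By \eqref{eq:weights} with $x=0$ and $L=0$, the sum $\sum_\theta n_\theta\P(B_t\in\cC_\theta)$ is bounded. Lemma~\ref{lem:test} now gives $\sum_v\E(I_v'\mid\cF_L)=o_\P(1)$.

Combining this with Step~1, \eqref{eq:proj} and \eqref{eq:main} proves the claim outside an event of probability at most $\e^{-A}$, and $A$ is arbitrary.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\Theta=\int c(\phi(\theta,\cdot))Z(\theta)\mu(\dd\theta)$. We sum over $v$ in Lemma~\ref{lem:upper}, use Lemma~\ref{lem:Z}, and let $\epsilon\to0$. This gives
\[
\sum_vP_v^1\le\Theta+o_\P(1),\qquad\sum_vP^2_v\le c_\infty Z(\mu)-\Theta+o_\P(1).
\]
By Lemma~\ref{lem:lower}, the two sums add up to at least $c_\infty Z(\mu)-o_\P(1)$. Hence $\sum_vP_v^1=\Theta+o_\P(1)$. The same two lemmas give $\max_vP_v^1=o_\P(1)$. Let $\cE'_t=\sum_{u\in\cN_t}\delta_{(\theta_u,y_u)}$. By the branching property,
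\[
\E\big(\e^{-\cro{\cE'_t,\phi}}\bigm|\cF_L\big)=\prod_{v\in\cN_L}(1-P^1_v)=\e^{-\Theta}+o_\P(1).
\]
Thus $\E(\e^{-\cro{\cE'_t,\phi}})\to\E(\e^{-\Theta})$. By Campbell's formula, this is the Laplace functional of the limit described in the theorem.

The functions \eqref{eq:class}, with $y_0$ arbitrary, form a convex cone. We therefore obtain joint convergence in law for finitely many of them, and so convergence in law on their linear span. In particular, the number of atoms of $\cE_t'$ above any level is tight. Translating a fixed $\phi$ upward by $y$ multiplies $\Theta$ by $\e^{-\sqrt2y}$, so the highest atom is bounded above in probability. Every compactly supported continuous function on $T\times\R$ is a uniform limit of elements of the span that vanish below a common level. Hence $\cro{\cE'_t,\phi}$ converges in law for every bounded continuous $\phi$ vanishing below some level.

With probability tending to $1$, all particles lie in $Q_t$. Then \eqref{eq:clip} and \eqref{eq:active} show that $(R\theta_u,y_u)$ and the atom of $\cE_t$ associated with $u$ differ by $o(1)$, uniformly over the particles for which either height lies in $[-\log t,\log t]$. So $\cE_t$ has the same limit. The law of the maximum follows, as in \cite[Lemma 4.4]{BBCM22}. Together with Lemma~\ref{lem:Z}, this proves (ii).

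By Lemma~\ref{lem:dir} and (ii), every sequence of times tending to infinity has a subsequence along which $M_t-m_t$ converges in law to a finite random variable. This proves (i).\qed

\section{Application to branching Gaussian fields and Ornstein-Uhlenbeck dynamics}\label{sec:appl}

Symmetry identifies $\mu$ without any knowledge of the tail of $N(B_1)$.

\begin{corollary}\label{cor:sym}
Suppose that a group of continuous linear automorphisms of $E$ preserves $N$ and the law of $B_1$, and acts transitively on $S$. Then $\cE_t$ and $M_t-m_t$ converge in law as $t\to\infty$, and $\mu$ is the invariant probability measure on $S$.
\end{corollary}

\begin{proof}
Each $\mu_t$ is invariant, hence so is each limit. The group acts transitively by isometries on the compact space $(S,|\cdot|)$, which therefore carries only one invariant probability measure.
\end{proof}

The corollary applies to the norm of a Hilbert space with any covariance, since $S$ is then the unit sphere of the top eigenspace. It also applies when $B_1$ is any continuous stationary Gaussian field of variance $1$ on a torus and $N$ is its maximum. In that case $S$ consists of the evaluations at points, on which translations act transitively.

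\subsection{Corrections of polynomial order}

Let $E=\ell^1$ and let $N$ be its norm. Let $B_1$ have independent coordinates of standard deviations $\sigma_n>0$, with $\sum\sigma_n<\infty$ and $\sum\sigma_n^2=1$. Then $S=\{-1,1\}^{\mathbb N}$, and Corollary~\ref{cor:sym} applies to the group of sign changes. Since $\E(\e^{\lambda|W_1|})=2\Phi(\lambda)\e^{\lambda^2/2}$,
\begin{equation}\label{eq:l1}
m_t=\sqrt2t+\frac1{\sqrt2}\sum_n\log\big(2\Phi(\sqrt{2t}\,\sigma_n)\big)-\frac3{2\sqrt2}\log t .
\end{equation}
The sum is comparable to $\sum_n\min(1,\sqrt t\,\sigma_n)$. If $\sigma_n$ is proportional to $n^{-p}$ with $p>1$, then $m_t-\sqrt2t$ is of order $t^{1/(2p)}$, and yet $M_t-m_t$ converges in law. If $\sum\sigma_n\log(1/\sigma_n)=\infty$, then $\int^\infty(m_t-\sqrt2t)t^{-3/2}\dd t=\infty$. So the front itself can fail Kolmogorov's test, although the barriers $F_\theta$ always pass it.

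\begin{remark}
In general $M_t-m_t$ does not converge. Take two independent copies of this example, with sequences $\sigma'$ and $\sigma''$ and centrings $m'_t$ and $m''_t$, and let $N$ be the larger of the two norms. Give alternately to $\sigma'$ and $\sigma''$ a block of $j!$ terms equal to $s_j$, where $s_1$ is small and $\sum_{i>j}i!\,s_i\le s_j$. Add one term to each sequence to normalise it. At $\sqrt{2t}=1/s_j$, block $j$ contributes a constant times $j!$ to \eqref{eq:l1}, and all other terms contribute $O((j-1)!)$. Thus $m_t'-m_t''$ is unbounded above and below.

By symmetry, every limit of $\mu_t$ has the form $\alpha\mu'+(1-\alpha)\mu''$, where $\mu'$ and $\mu''$ are uniform on the two sets of signs. By Lemma~\ref{lem:tail}, the values $\alpha=0$ and $\alpha=1$ occur, and by continuity in $t$ so does $\alpha=1/2$. If $M_t-m_t$ converged, then $Z(\mu')$, $Z(\mu'')$ and their average would have the same Laplace transform. Strict convexity would force $Z(\mu')=Z(\mu'')$ a.s. This is impossible: given the genealogy, these variables are independent, and the displacement of the initial particle makes them non-constant.
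\end{remark}

\subsection{Ornstein-Uhlenbeck dynamics}

Keep the genealogy of a one-dimensional branching Brownian motion fixed, and let the Gaussian noise on its branches evolve as a stationary Ornstein-Uhlenbeck process in a second time $\tau\in[0,1]$, with correlation $\e^{-|\tau-\tau'|}$. For each $\tau$ we see a standard branching Brownian motion, whose maximum $M_t(\tau)$ is $m_t^0+O(1)$ in probability.

\begin{corollary}
Let $Z(\tau)$ be the limit of the derivative martingale at time $\tau$ of the dynamics. For all $y\in\R$,
\[
\lim_{t\to\infty}\P\Big(\max_{\tau\in[0,1]}M_t(\tau)\le\sqrt2t-\tfrac1{2\sqrt2}\log t+y\Big)=\E\exp\Big(-\sqrt2\,\kappa\,\e^{-\sqrt2y}\int_0^1Z(\tau)\,\dd\tau\Big).
\]
\end{corollary}

\begin{proof}
Take for $E$ the continuous functions on $[0,1]$, for $N$ the maximum, and for $B_1$ a stationary Ornstein-Uhlenbeck process. The set $S$ consists of the evaluations at points $\tau$, which $R$ maps to the functions $\e^{-|\cdot-\tau|}$. By Pickands' theorem \cite{Pic69}, $\P(\max_IB_1>r)\sim|I|\,r^2(1-\Phi(r))$ for every interval $I$ of length $|I|>0$. With Lemma~\ref{lem:tail}, this gives
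\[
m_t=\sqrt2t-\tfrac1{2\sqrt2}\log t+\tfrac1{\sqrt2}\log2+o(1).
\]
A function uniformly close to $\e^{-|\cdot-\tau|}$ attains its maximum near $\tau$. So every limit $\mu$ satisfies $\mu(I)\le|I|$ for all relatively open intervals $I$, and $\mu$ is Lebesgue measure. We conclude by Theorem~\ref{thm:main}.
\end{proof}

\section{Open questions and future work}

For branching Brownian motions with variable speed, the decorations $\fD^\rho$ with $\rho>1$ appear \cite{BH15,BBCM22}. Theorem~\ref{thm:ld} suggests that they too are the same in every Banach space when the variance profile lies strictly below the diagonal. The case of decreasing variance looks different. There the one-dimensional correction is of order $t^{1/3}$, and the gain of order $t^\alpha$ in \eqref{eq:l1} may compete with it.

Our proof is Gaussian at three places: the isoperimetric inequalities, the independence of orthogonal projections, and the majorizing measure theorem. For a branching random walk with non-Gaussian steps, it would be interesting to know whether the coefficient $3/2$ in \eqref{eq:mt} can fail, and whether this is related to the failure of the central limit theorem in $E$.

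Finally, we have kept the space fixed. One may ask for bounds on $M_t-m_t$ that depend only on $\E N(B_1)$, and for the behaviour of the maximum when this quantity grows with $t$.

\appendix
\section{Proof of Lemma~\ref{lem:ballot}}

We combine optional stopping with Harris' inequality, in the manner of \cite{DSW18}. Let $b(s)=a+6F_\theta(s)+\gamma s$ and $\tau=\inf\{s:W_s>b(s)\}$, so that $O=\{\tau>r\}$ a.s. Since $F_\theta$ is increasing, Lemma~\ref{lem:test} implies $F_\theta(s)/\sqrt s\to0$. An integration by parts then gives
\begin{equation}\label{eq:ibp}
\frac{F_\theta(L)}{\sqrt L}+\int_L^\infty\frac{F'_\theta(s)}{\sqrt s}\,\dd s=\frac12\int_L^\infty F_\theta(s)s^{-3/2}\dd s\le J_L .
\end{equation}
In particular $L^{-1/2}\le J_L$. Using also $F_\theta'\le1$ and $\gamma\le r^{-1/2}$, we get $\int_0^rb'(s)s^{-1/2}\dd s\le C$.

Let $d(s)=\E(b(s)-W_s;\tau>s)$. By optional stopping,
\[
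d(s)=\E\big(b(s\wedge\tau)\big)=b(0)+\int_0^sb'(s')\,\P(\tau>s')\,\dd s' .
\]
Both $(W_s)_-$ and $\ind{\tau>s}$ are non-increasing functions of the increments of $W$. Harris' inequality therefore gives
\[
d(s)\ge\E\big((W_s)_-;\tau>s\big)\ge\sqrt{s/2\pi}\;\P(\tau>s).
\]
We insert this bound in the previous identity and apply Gronwall's lemma. We obtain $d(s)\le Cb(0)\le C(1+a)$ and $\P(\tau>s)\le C(1+a)/\sqrt s$ for $s\le r$. This proves the first estimate.

Since $b>0$, the event $O\setminus O'$ is a.s.\ equal to $\{\tau>L\}\cap\{W<0\text{ on }[L,r]\}$. By optional stopping again,
\[
\E\big((W_r)_-;O\setminus O'\big)=\E\big((W_L)_-;\tau>L\big)\ge d(L)-b(L)\,\P(\tau>L).
\]
Therefore
\[
\E\big((W_r)_-;O'\big)\le d(r)-d(L)+b(L)\,\P(\tau>L)\le C(1+a)\Big(\int_L^r\frac{b'(s)}{\sqrt s}\,\dd s+\frac{b(L)}{\sqrt L}\Big).
\]
By \eqref{eq:ibp}, the last bracket is at most $(a+6)J_L+3\gamma\sqrt r$.\qed

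\end{document}
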